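\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\epsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\Cp}{\operatorname{cap}}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}

\begin{document}

\title[Sharp local smoothing in the plane]{Sharp local smoothing for fractional Schr\"odinger equations in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the local smoothing conjecture for fractional Schr\"odinger equations in two space dimensions, with the endpoint regularity, for every $\alpha\in(0,1)\cup(1,\infty)$. We also obtain a partial range in higher dimensions.
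\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge3$ and $\alpha\in(0,1)\cup(1,\infty)$. With $e(t)=e^{2\pi it}$, put
\[
U(t)f(x)=\int_{\R^{n-1}}\widehat f(\xi)\,e(x\cdot\xi+t|\xi|^\alpha)\,d\xi .
\]
Up to a rescaling of time, this solves $i\partial_tu+(-\Delta)^{\alpha/2}u=0$ with data $f$. Let $W^{\beta,p}$ be the Bessel potential space, and let $\beta_c=\alpha\big((n-1)(\frac12-\frac1p)-\frac1p\big)$.

\begin{conjecture}\label{conj}
If $\frac{2n}{n-1}<p<\infty$ and $\beta>\beta_c$, then
\begin{equation}\label{LS}
\|U(t)f\|_{L^p(\R^{n-1}\times[0,1])}\lesssim\|f\|_{W^{\beta,p}(\R^{n-1})}.
\end{equation}
\end{conjecture}

Gan, Oh and Wu \cite{GOW} proved \eqref{LS} for $\beta>\beta_c$ when $n=3$ and $p\ge13/4$. For $n>3$ they treated $\alpha>1$, in the range of the restriction theorem of \cite{HZ}. Our main result settles the case $n=3$ and includes the endpoint.

\begin{theorem}\label{main}
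Let $n=3$, $\alpha\in(0,1)\cup(1,\infty)$ and $3<p<\infty$. Then \eqref{LS} holds with $\beta=\beta_c$.
\end{theorem}

The exponent $\beta_c$ cannot be lowered; see \cite{RS}. In higher dimensions we do not reach the conjecture. We prove the following, which leaves the interval $\frac{2n}{n-1}<p<\frac{2(n-1)}{n-2}$ untreated.

\begin{theorem}\label{high}
Let $n\ge4$, $\alpha\in(0,1)\cup(1,\infty)$ and $\frac{2(n-1)}{n-2}\le p<\infty$. Then \eqref{LS} holds for every $\beta>\beta_c$.
\end{theorem}

For $\alpha=2$, Rogers \cite{R} showed that the conjecture follows from restriction estimates for the paraboloid, which are now available from \cite{O2}. For $\alpha>1$ see also \cite{RS,ST}. Our main concern is $\alpha<1$, where the surface $(\xi,|\xi|^\alpha)$ has negative curvature and, as far as we know, the range of \cite{GOW} has not been improved. For negatively curved surfaces in $\R^3$, restriction estimates are known for $p>22/7$ \cite{DW,GLX}. Temur \cite{Te} recently reached $p>3$ for the hyperbolic paraboloid.

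Theorem \ref{main} rests on a geometric theorem of OpenAI \cite{O1}, stated as Theorem \ref{geo} below. Theorem \ref{high} is a short consequence of their local smoothing theorem for the wave equation \cite{O2}. Both are recent preprints, which we use as black boxes.

The general plan comes from \cite{WW,O1,Te}. One follows wave packets from short to long time intervals, measures their concentration with ellipses, and applies the geometric theorem where the set of times is regular. From \cite{Te} we also take the use of rectangles of varying eccentricity and the counting along paths of packets. The new difficulty is that for $\alpha<1$ the asymptotic curves are spirals rather than lines. The thinnest rectangles then rotate with the frequency, the surface is not close to a quadric on them, and the counting argument fails. Section \ref{curved} shows that at such a scale one can either pass to rounder rectangles at no cost, or reduce to an $\ell^{3/2}$ sum over packets. In place of refined decoupling we use an analysis in the style of \cite{BG}, with a choice of scale inspired by \cite{BD}.

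\medskip
\noindent\textbf{Organization.} Section 2 reduces Theorem \ref{main} to a local $L^3$ estimate and sets up the wave packets. Sections 3 and 4 prove that estimate for $\alpha<1$ and $\alpha>1$. The appendix proves Theorem \ref{high}.

\medskip
\noindent\textbf{Notation.} Ellipses are centred at the origin. Constants may depend on $\alpha$. In exponents, $O(\e)$ means at most an absolute multiple of $\e$.

\section{Preliminaries}

\subsection{Reduction to a local estimate}
Until the appendix $n=3$, so $\beta_c=\alpha(1-3/p)$. Fix $\psi\in C_c^\infty(\R^2\setminus\{0\})$ and write $u=U(t)\psi(D)f$.

\begin{proposition}\label{local}
Let $R\ge2$ and let $f$ be supported in a disc of radius $R$. Suppose that $\|f\|_2\le A$ and $\min(R\|f\|_\infty,\|\psi\widehat f\|_\infty)\le A$. Then for every $\e>0$,
\[
\int_0^R\!\!\int_{\R^2}|u|^3\,dx\,dt\le C_\e R^\e A\|f\|_2^2 .
\]
\end{proposition}

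\begin{proof}[Proof of Theorem \ref{main}, assuming Proposition \ref{local}]
\emph{Step 1: a single frequency.} We first show that
\begin{equation}\label{one}
\|u\|_{L^p(\R^2\times[0,R])}\lesssim R^{1-2/p}\|f\|_p\qquad(p>3).
\end{equation}
The kernel of $U(t)\psi(D)$ decays rapidly for $|x|\ge CR$, so we may take $f$ supported in a disc of radius $R$. By Marcinkiewicz interpolation we may take $|f|\le1_\Omega$, with $\Omega$ inside that disc. Then $|u|\lesssim R$. Let $E=\{|u|>\lambda,\ 0\le t\le R\}$ and $L=R/\lambda\gtrsim1$. It suffices to prove, for every $\e>0$, that
\begin{equation}\label{weak}
\lambda^3|E|\lesssim_\e L^\e R|\Omega| .
\end{equation}
The Stein--Tomas theorem gives $\lambda^4|E|\lesssim R^2|\Omega|$, which handles bounded $L$. It also shows that $E$ meets $O(L^4)$ unit cubes.

Apply Tao's covering lemma \cite{Tao}, starting from radius $L$. It covers $E$ by $O(L^{\e/2})$ families of cubes. Each family consists of $O(L^4)$ cubes of a common side $\rho\in[L,L^{C_\e}]$, which are $\rho^{10}$-separated. If $L^{2C_\e}\ge R$, then \eqref{weak} follows directly from Proposition \ref{local}. So assume $\rho^2\le R$.

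For a cube $B$ with initial time $t_B$, put $f_B=\phi_Bu(\cdot,t_B)$, where $\phi_B$ is a bump equal to $1$ on the $C\rho$-neighbourhood of the base of $B$. Let $\tilde\psi=1$ on the support of $\psi$. On $B$,
\[
u=U(t-t_B)\tilde\psi(D)f_B+O(\rho^{-100}R).
\]
For $\xi\in\operatorname{supp}\tilde\psi$, the value $\widehat{f_B}(\xi)$ is the pairing of $f$ with a wave packet of width $R/\rho$ and $L^2$ norm $O(\rho)$. That packet has $L^1$ norm $O(R)$, so $\|\tilde\psi\widehat{f_B}\|_\infty\lesssim R$. Proposition \ref{local} at scale $C\rho$ now gives $\lambda^3|E\cap B|\lesssim L^{\e/2}R\|f_B\|_2^2$.

The space-time kernel is $O(|(x,t)|^{-1})$. Hence the maps $f\mapsto f_B$ in one family are almost orthogonal, with cross terms of norm $O(\rho^{-8})$. Thus $\sum_B\|f_B\|_2^2\lesssim|\Omega|$, and \eqref{weak} follows.

\emph{Step 2: summing the frequencies} (compare \cite{RS}). The low frequency part of $U(t)$ has an integrable kernel. Let $P_k$, $k\ge1$, be Littlewood--Paley projections, and let $\tilde P_k$ be similar projections with $\tilde P_kP_k=P_k$. Put $u_k=2^{-k\alpha}U(t)\tilde P_kg_k$. We claim that for $p>3$,
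\begin{equation}\label{sum}
\Big\|\sum_ku_k\Big\|_{L^p(\R^2\times[0,1])}^p\lesssim\sum_k2^{-3k\alpha}\|g_k\|_p^p .
\end{equation}
Taking $g_k=2^{k\alpha}P_kf$ then proves the theorem.

The operator and the measure in \eqref{sum} do not depend on $p$. By interpolation we may therefore assume $|g_k|\le1_{\Omega_k}$. Let $u_k^*(x,t)$ be the supremum of $|u_k(\cdot,t)|$ over the dyadic square of side $2^{-k}$ containing $x$. Fix $p_0\in(3,p)$. By \eqref{one} with $R=2^{k\alpha}$ and Bernstein's inequality,
\[
\|u_k^*\|_{p_0}^{p_0}\lesssim2^{-3k\alpha}|\Omega_k| .
\]
The kernel of $U(t)\tilde P_k$ has bounded $L^1$ norm outside $|x|\le C2^{k(\alpha-1)}$. So for a dyadic square $q$ of side $2^{-j}$, $1\le j\le k$, Plancherel's theorem gives
\[
\int_qu_k^*(x,t)^2dx\lesssim4^{-k\alpha}(2^{-j}+2^{k(\alpha-1)})^2\lesssim4^{-\min(\alpha,1)(k-j)}|q| .
\]
In particular $u_k^*\lesssim1$.

At a fixed time, the set $E_{k,l}=\{u_k^*>2^{-l}\}$ is a union of dyadic squares of side $2^{-k}$, and $\sum_{k\ge j}|E_{k,l}\cap q|\lesssim(1+|l|)|q|$. Expand the $\lceil p\rceil$-th power, order the indices, and sum the largest one first. This gives
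\[
\int\Big(\sum_k1_{E_{k,l}}\Big)^pdx\lesssim(1+|l|)^p\sum_k|E_{k,l}| .
\]
Integrating in $t$, we obtain
\[
\Big\|\sum_ku_k^*\Big\|_p\lesssim\sum_{l\ge-C}(1+|l|)2^{-l(1-p_0/p)}\Big(\sum_k2^{-3k\alpha}|\Omega_k|\Big)^{1/p},
\]
which proves \eqref{sum}.
\end{proof}

\subsection{Wave packets}
Through Section 3 we assume $0<\alpha<1$. We take $R$ to be a large power of $2$, $\operatorname{supp}f\subset B(0,R)$ and $\|f\|_2=1$. Fix a small $\e>0$.

A parameter $\delta>0$ is chosen after all the others. We write $X\la Y$ if $X\lesssim R^{C\delta}Y$, with $C$ independent of $\delta$. To \emph{enlarge} a set is to dilate it by such a factor in the space variables; the factor may grow at each of boundedly many steps. We omit errors $O(R^{-100})$ caused by Schwartz tails. In particular we discard the region $|x|>R^2$.

Let $h(\xi)=|\xi|^\alpha$ and $\lambda=(1-\alpha)^{-1/2}$. Identifying $\R^2$ with $\mathbb C$, put
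\[
\xi(s)=\exp\big(\lambda(s_1+s_2)+i(s_1-s_2)\big),\qquad v(s)=-\nabla h(\xi(s)).
\]
We may assume that $\psi$ is supported in the image of a small square. With $e_j=\partial_j\xi$, a computation gives $\nabla^2h(e_j,e_j)=0$ and $\nabla^2h(e_1,e_2)\ne0$. Since $\partial_1e_1=(\lambda+i)e_1$ is not parallel to $e_1$, differentiating the first identity gives $\nabla^3h(e_1,e_1,e_1)\ne0$. Also
\begin{equation}\label{dv}
\partial_1v=((\alpha-1)\lambda+i)v,\qquad\partial_2v=((\alpha-1)\lambda-i)v .
\end{equation}

A \emph{shape} is a pair $a=(a_1,a_2)$ of powers of $2$ such that
\[
a_1,a_2\le R^{-\e},\qquad\mu(a):=\max\Big(\frac{a_1^2}{a_2},\frac{a_2^2}{a_1}\Big)\le1,\qquad r(a):=\frac1{a_1a_2}\le R .
\]
A \emph{box} $S$ of shape $a$ is a dyadic $a_1\times a_2$ rectangle in the $s$-plane. Let $\{\chi_S\}$ be a smooth product partition of unity adapted to these boxes, and put $u_S=\chi_S(D)u$. Evaluating at the centre of $S$, put $v_S=v$ and
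\[
C_S=\{a_1\zeta_1\partial_1v+a_2\zeta_2\partial_2v:|\zeta|\le1\}.
\]
This ellipse has semiaxes comparable to $a_1$ and $a_2$.

Write $r=r(a)$. To \emph{normalize} $S$, substitute $\xi=\xi_S+a_1\zeta_1e_1+a_2\zeta_2e_2$, make the dual substitution in $x-tv_S$, and divide time by $r$. After a modulation and an $L^2$ normalization, $u_S$ becomes a solution with bounded frequency support and a phase $h_S$. If $a_1\ge a_2$ and $\mu=\mu(a)$, Taylor's theorem gives, in every $C^k$,
\begin{equation}\label{normal}
h_S(\zeta)=c_S\zeta_1\zeta_2+\mu d_S\zeta_1^3+O(a_1),\qquad|c_S|\sim|d_S|\sim1 .
\end{equation}
In particular $\nabla h_S$ is bi-Lipschitz on bounded sets. Up to additive constants,
\begin{equation}\label{coords}
s_1/a_1=\zeta_1+O(a_1),\qquad s_2/a_2=\zeta_2+O(\mu).
\end{equation}

A \emph{packet} $b$ of shape $a$ consists of a box $S$ and a unit lattice cube in its normalized coordinates, lying in $0\le t\le R$. In the original coordinates it is a tube over a dyadic time interval $I_b$ of length $r$. It has velocity $v_b=v_S$, initial centre $x_b$, and cross-section comparable to $rC_b$, where $C_b=C_S$. Its \emph{mass} is
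\[
m_b=\frac1r\int_b|u_S|^2\,dx\,dt,\qquad\text{and}\qquad m(Q)=\sum_{b\in Q}m_b .
\]

Let $a'\le a$ componentwise. A packet $p$ of shape $a'$ is a \emph{parent} of $b$ if the supports of their cutoffs meet, $I_b\subset I_p$, and $b$ lies in the enlargement of $p$. In that case
\begin{equation}\label{nest}
C_p\subset O(1)C_b,\qquad v_p-v_b\in O(1)C_b,\qquad r(a)C_b\subset O(1)r(a')C_p .
\end{equation}

For a dyadic cube $B$ of side $\sigma$ in normalized coordinates and a solution $g$, let $m(g,B)$ be $\sigma^{-1}$ times the integral of $|g|^2$ over the enlargement of $B$. We use two standard consequences of kernel decay, conservation of mass and local $L^2$ orthogonality.
\begin{enumerate}
\item[(W1)] The integral of $|g|^2$ over any time slice of $B$ is $\la m(g,B)$. If $\chi$ is smooth at scale $1/\sigma$, then $m(\chi(D)g,B)\la m(g,B)$. If $\chi$ is also supported in a $1/\sigma$-square, then $\sup_B|\chi(D)g|^2\la\sigma^{-2}m(g,B)$.
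\item[(W2)] We have $m(u_S,B)\la\sum_pm_p$, summed over the packets $p$ of shape $a/\sigma$ that are parents of all packets in $B$. The same bound holds with the packets of shape $a/\sqrt\sigma$ that are parents of some packet in $B$.
\end{enumerate}

\begin{lemma}\label{classes}
Let $F$ be an ellipse with major semiaxis $L\le R^{O(1)}$, let $v\in\R^2$, and let $1\le M\le1/\mu(a)$. Consider the boxes $S$ of shape $a$ with $|v_S-v|\la L+M\max a_j$. They split into $\la1$ classes, in each of which the sets $F+MC_S$ are comparable to one ellipse, up to a factor $\la1$.
\end{lemma}

\begin{proof}
If $L\ge M\max a_j$, then $F+MC_S$ is comparable to an ellipse with the same axes as $F$ and major semiaxis $L$. Its minor semiaxis takes $O(\log R)$ dyadic values. Otherwise the centres of the boxes are within $\la M\max a_j\le\min a_j/\max a_j$ of each other. By \eqref{dv}, all the $C_S$ are then comparable.
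\end{proof}

\subsection{Capacity}
For an ellipse $F$ with semiaxes $L\ge w$, put $W(F)=L^{1+\e}w^{1-\e}$. Let $W_a$ be the common order of magnitude of $W(C_S)$ for boxes of shape $a$. A \emph{test} $\cT=(I,F,v,x)$ \emph{contains} a packet $b$ of shape $a$ if
\[
I_b=I,\qquad C_b\subset F,\qquad v_b\in v+F,\qquad x_b\in x+r(a)F .
\]
We write $W(\cT)=W(F)$. Only tests with $L\lesssim R^2$ matter. For a nonempty set $Q$ of packets of one shape, define
\[
\Cp(Q)=\sup\{\nu(Q):\nu\ge0,\ \nu(\cT)\le W(\cT)\text{ for all tests }\cT\}.
\]
By linear programming duality, $\Cp(Q)$ is the infimum of $\sum y_\cT W(\cT)$ over weights $y_\cT\ge0$ with $\sum_{\cT\ni b}y_\cT\ge1$ for all $b\in Q$. The quantity we propagate is
\[
G(a)=1+\sup_Q\frac{m(Q)^3}{\Cp(Q)},
\]
where $Q$ ranges over sets of packets of shape $a$.

Suppose that $\mathcal G$ is a collection of sets of packets of shape $a$. Suppose each set lies in a test with $W\le W_0$, and each packet lies in $\la1$ sets. Then
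\begin{equation}\label{groups}
\sum_{Q\in\mathcal G}m(Q)^{3/2}\la(W_0G(a))^{1/2}.
\end{equation}
Indeed, we may pigeonhole to $N$ sets of comparable mass $m$. Their union has mass $\ga Nm$ and capacity at most $NW_0$.

The following is \cite[Theorem 2.2]{O1}, in the form recorded in \cite[Section 2.1]{Te}, with $\kappa=\e<1/10$.

\begin{theorem}\label{geo}
Let $0<\gamma\le1$ and $\zeta>0$. There is $\e_0>0$ such that the following holds for all $D\ge1$ and $\omega>0$, and all sufficiently large powers $M$ of $2$. Let $(\ell,T)$ be a finitely valued random pair with $T\in M^{-1}\mathbb Z\cap[0,1)$. Let $V,X$ be vectors in the unit disc determined by $\ell$. Assume:
\begin{enumerate}
\item Given $\ell$, for each dyadic $1\le N\le M$, the law of $T$ charges at most $M^{\e_0}N^\gamma$ dyadic intervals of length $1/N$, each with probability at most $M^{\e_0}N^{-\gamma}$.
\item $\Pr(V\in v+F,\ X\in x+F)\le K_0W(F)$ for all $v,x$ and all ellipses with $M^{-D}\le w\le L\le1$.
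\end{enumerate}
Then some measure $\nu$ of mass at least $M^{-\omega}$, dominated by the law of $(\ell,T)$, satisfies
\[
\nu(T=t,\ V\in v+F,\ X+tV\in x+M^{-1}F)\le M^{-1-2\gamma+10\e+\zeta+\omega}K_0W(F)
\]
for all $t,v,x$ and all ellipses with $M^{1-D}\le w\le L\le1$.
\end{theorem}

By compactness, we may take $\e_0$ independent of $\gamma\in[\e,1]$ if we replace $10\e+\zeta+\omega$ by $O(\e)$. We fix such an $\e_0$.

\section{A proof for $\alpha<1$}

\subsection{Broad and narrow packets}
Let $J=\lceil1/\e\rceil$. Below, $H$ is a power of $4$ comparable to a fixed positive power of $R$.

\begin{lemma}\label{BN}
There is $N_0=N_0(\e)\ge3$ with the following property. If $H^{N_0}\le R^\e$ and $r(a)\le R^{1-\e}$, then the packets of shape $a$ split into six classes. Each class $\cX$ is of one of three kinds.
\begin{enumerate}
\item[(i)] For a shape $a'$ equal to $(a_1/H,a_2)$ or $(a_1,a_2/H)$, every $b\in\cX$ satisfies $m_b\la H^{-1}\max_pm_p$, where $p$ runs over its parents of shape $a'$.
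\item[(ii)] For one $\sigma$, every $b\in\cX$ satisfies $m_b\la\sigma^{\e-2}m(u_S,B)$, where $B$ is the $\sigma$-cube containing $b$.
\item[(iii)] For one $\sigma_0$, for each $\sigma=\sigma_0^{2^j}$ with $0\le j\le J$, and for every box $S$ and $\sigma$-cube $B$,
\[
\sum_{b\in\cX,\ b\subset B}m_b^{3/2}\la\sigma^\e m(u_S,B)^{3/2}.
\]
\end{enumerate}
All the numbers $\sigma$ are powers of $H$ in $[H,H^{N_0/2}]$.
\end{lemma}

\begin{proof}
By symmetry assume $a_1\ge a_2$. Normalize $S$ and put $g=u_S$. Choose successively a large power $K_1$ of $H$, a large power $\sigma_0$ of $K_1$, the number $K=\sigma_0^{2^J}$, and a large power $\sigma_0'$ of $K$. The exponents depend only on $\e$.

Fix a $K$-cube $B_*$ and put $m_*=m(g,B_*)$. Packets $b\subset B_*$ with $m_b\le K^{-2}m_*$ form a class of kind (ii). Consider any other $b\subset B_*$. Decompose $g=\sum g_\theta$ smoothly into $1/K$-squares. Call $\theta$ \emph{significant} if $m(g_\theta,B_*)\ge K^{-20}m_*$. By (W1), the sum of the remaining pieces is $O(K^{-5}m_b^{1/2})$ near $B_*$. The same is true after applying any of the multipliers below.

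\emph{The trilinear case.} Suppose there are three significant squares whose images under $\nabla h_S$ span only triangles of area $\gtrsim K^{-2}$. Then $m_b\le K^{21}\prod_im(g_{\theta_i},B_*)^{1/3}$. For solutions $g_i$ with these frequency supports, the multilinear restriction theorem \cite{BCT} gives
\[
\int_B|g_1g_2g_3|\lesssim K^C\sigma^{\e/2}\prod_i\|g_i(0)\|_2
\]
on each $\sigma$-cube $B$. (The power of $K$ comes from a linear change of variables and a subdivision into smaller caps.) Apply this to translates of the $g_{\theta_i}$ localized near $B$, and sum over the triples. We get a class of kind (iii), with $\sigma_0'$ in place of $\sigma_0$.

\emph{The planar case.} Otherwise there are a unit vector $\omega$ and a number $c$ such that all significant squares lie in
\[
\Gamma=\{\zeta:\omega\cdot\nabla h_S(\zeta)=c+O(1/K)\}.
\]
Put $q(\zeta)=\nabla^2h_S(\zeta)(\omega,\omega)$. Since $a_1\le H^{-3}$, \eqref{normal} gives
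\begin{align*}
q&=2\omega_1(c_S\omega_2+3\mu d_S\omega_1\zeta_1)+O(H^{-3}),\\
\omega\cdot\nabla h_S&=c_S(\omega_1\zeta_2+\omega_2\zeta_1)+3\mu d_S\omega_1\zeta_1^2+O(H^{-3}).
\end{align*}
We claim that $Z=\{\zeta\in\Gamma:|q|\le H^{-2}\}$ is covered by $O(1)$ boxes of one of the shapes in (i).

If $|\omega_1|\le1/H$, then $\zeta_1$ varies by $O(1/H)$ on $\Gamma$. Suppose $|\omega_1|>1/H$ and $Z\ne\emptyset$. The formula for $q$ then forces $|\omega_1|\sim1$, and $|c_S\omega_2+3\mu d_S\omega_1\zeta_1|\lesssim H^{-2}$ on $Z$. If $\mu>1/H$, it follows that $\zeta_1$ varies by $O(1/H)$ on $Z$. If $\mu\le1/H$, then $|\omega_2|\lesssim1/H$, so $\zeta_2$ varies by $O(1/H)$ on $\Gamma$. The pair $(a_1/H,a_2)$ is always a shape, and $(a_1,a_2/H)$ is a shape when $\mu\le1/H$. The claim follows from \eqref{coords}.

Hence $g$ is the sum of $O(1)$ pieces $\chi_S(D)u_{S'}$, with $S'$ of that shape, and of $\tilde\chi(D)g$. Here $\tilde\chi$ is smooth at scale $1/H$ and vanishes on $Z$. If the former pieces contribute a third of $\|g\|_{L^2(b)}$, then $b$ is of kind (i), by Bernstein's inequality on the parents.

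Otherwise, decompose the significant part of $\tilde\chi(D)g$ into pieces $g_\tau$ on $1/K_1$-squares. Then $m_b^{1/2}\lesssim\sum_\tau\|g_\tau\|_{L^2(b)}$. Let $\tau_1$ give the largest term. If $m_b\le CH^{12}\|g_{\tau_1}\|^2_{L^2(b)}$, then (W1) shows that $b$ is of kind (ii) with $\sigma=K_1$. If not, some $\tau_2$ at distance $\rho\ge H^3/K_1$ from $\tau_1$ satisfies
\begin{equation}\label{bil}
m_b\lesssim K_1^4\|g_{\tau_1}\|_{L^2(b)}\|g_{\tau_2}\|_{L^2(b)} .
\end{equation}

Let $\sigma_0\le\sigma\le K$. Take $\eta_i,\eta_i'$ in the frequency support of $g_{\tau_i}$. Suppose that $\eta_1+\eta_2$ and $h_S(\eta_1)+h_S(\eta_2)$ agree with their primed versions up to $O(1/\sigma)$, and put $d=\eta_1'-\eta_1$. The vector $\nabla h_S(\eta_1)-\nabla h_S(\eta_2)$ has length $\gtrsim\rho$ and $\omega$-component $O(1/K)$. Taylor's theorem and $\eta_1,\eta_1'\in\Gamma\setminus Z$ therefore give
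\[
\rho|d\cdot\omega^\perp|\lesssim|d|^2+\sigma^{-1},\qquad H^{-2}|d\cdot\omega|\lesssim|d\cdot\omega^\perp|+|d|^2+K^{-1}.
\]
As $|d|\lesssim1/K_1$, these imply $|d|\lesssim K_1/\sigma$.

Now localize $g_{\tau_1}$ and $g_{\tau_2}$ to a $\sigma$-cube $B$. Their space-time Fourier supports $\mathcal N_1,\mathcal N_2$ then satisfy $|\mathcal N_1\cap(z-\mathcal N_2)|\lesssim K_1^2\sigma^{-3}$ for all $z$. By Plancherel, Cauchy--Schwarz and local constancy on unit cubes,
\[
\sum_{b\subset B}\|g_{\tau_1}\|_{L^2(b)}^2\|g_{\tau_2}\|_{L^2(b)}^2\la K_1^2\sigma^{-1}m(g_{\tau_1},B)\,m(g_{\tau_2},B).
\]
If $B$ contains one of the packets under consideration, then $m(g_\tau,B)\la m(g,B)$, by (W1) and the bound for the insignificant part. Since $B$ contains $\sigma^3$ packets, \eqref{bil} and H\"older's inequality give
\[
\sum m_b^{3/2}\la K_1^Cm(g,B)^{3/2}.
\]
This is a class of kind (iii).
\end{proof}

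\subsection{One step}

\begin{lemma}\label{step}
Let $H$ and $a$ be as in Lemma \ref{BN}, and let $Q$ be a set of packets of shape $a$ with $m(Q)\ge R^{-10}$. There are a shape $a'\le a$ with $M=r(a')/r(a)\in[H,H^{N_0}]$, a set $Q'$ of packets of shape $a'$, and integers $k,P\ge1$, such that:
\begin{enumerate}
\item every $p\in Q'$ is a parent of at least $k$ packets of $Q$ in each of $P$ distinct time intervals of length $r(a)$;
\item $m(Q)\la M^{O(\e)}\min\big(P,(kP^2)^{1/3}\big)\,m(Q')$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $Q$ lies in one class of Lemma \ref{BN}. For kind (i), and for kind (ii) with $a'=a/\sigma$, we have $m_b\la M^{\e-1}\sum_pm_p$, summed over the parents of $b$. Sum over $b$. Pigeonhole first the number $k$ of packets of $Q$ that $p$ is a parent of in a given time interval, and then the number $P$ of such intervals. This gives (1) and
\[
m(Q)\la M^{\e}\,\frac{kP}M\,m(Q').
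\]
Since $k\la M$ and $P\le M$, (2) follows.

For kind (iii), put $\sigma_j=\sigma_0^{2^j}$. Pigeonholing twice gives $Q_2\subset Q_1\subset Q$ with $m(Q_2)\ga m(Q)$, and dyadic numbers $k_j,P_j$ for $0\le j\le J$, with these properties:
\begin{itemize}
\item each unit time slice of a $\sigma_j$-cube that meets $Q_1$ contains between $k_j$ and $2k_j$ packets of $Q$;
\item each $\sigma_j$-cube that meets $Q_2$ has between $P_j$ and $2P_j$ slices meeting $Q_1$.
\end{itemize}
The numbers $\log P_j/\log\sigma_j$ lie in $[0,1]$. So some $j<J$ satisfies $P_{j+1}\le P_j^2\sigma_j^{2\e}$. Put $\sigma=\sigma_j$, $a'=a/\sigma$ and $k=k_j$.

For a $\sigma$-cube $B$, use (W1) on each slice, or else H\"older's inequality and (iii). This gives
\[
m(Q_2\cap B)\la\sigma^\e\min\big(P_j,(kP_j)^{1/3}\big)\,m(u_S,B).
\]
Apply (W2) and sum over $B$. Pigeonhole the number $P'$ of time intervals of length $\sigma r(a)$ in which a parent $p$ passes through a cube meeting $Q_2$. We obtain $Q'$ satisfying (1) with $P=P'P_j$, and
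\[
m(Q)\la\sigma^\e P'\min\big(P_j,(kP_j)^{1/3}\big)\,m(Q').
\]
Each enlarged $p$ lies in $\la1$ cubes of side $\sigma^2=\sigma_{j+1}$. Hence $P'P_j\la P_{j+1}$, and so $P'\la P_j\sigma^{2\e}$. Therefore $(P')^3kP_j\la\sigma^{2\e}kP^2$, which proves (2).
\end{proof}

\subsection{Iteration}
Let $H_1$ be the largest power of $4$ with $H_1^{N_0}\le R^\e$. Let $\Lambda$ be a power of $2$ comparable to $H_1^\e$.

\begin{proposition}\label{block}
Suppose that $r(a)\le R^{1-2\e}$ and $\mu(a)\le1/\Lambda$. Then there is a shape $a'$ such that $M_*=r(a')/r(a)\in[\Lambda^{1/3},\Lambda^{1/2}]$ and $G(a)\la M_*^{O(\e)}G(a')$.
\end{proposition}

\begin{proof}
Fix an integer $N\ge10/\min(\e,\e_0)$. Take $H\sim R^\eta$, with $\eta$ very small in terms of $\e$ and $N$. Let $Q$ nearly attain the supremum in $G(a)$. We may assume $m(Q)^3\ge\Cp(Q)\gtrsim1/R$.

Apply Lemma \ref{step} repeatedly until the total ratio $M_*$ exceeds $\Lambda^{1/3}$. We get sets $Q_0,\dots,Q_m=Q$, with time scales $r_0>\dots>r_m$, and numbers $k_j,P_j$ for the step between $Q_{j-1}$ and $Q_j$. The number $m$ is bounded independently of $R$ and $\delta$. Every shape that occurs has $\mu\le M_*/\Lambda\le1/M_*$, so Lemma \ref{classes} is available for all $M\le M_*$.

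Put $c_j=\min(P_j,(k_jP_j^2)^{1/3})$. Then $m(Q)\la M_*^{O(\e)}m(Q_0)\prod c_j$. It therefore suffices to prove
\begin{equation}\label{capgain}
\Cp(Q)\ga M_*^{-O(\e)}\Cp(Q_0)\prod_jc_j^3 .
\end{equation}

\emph{Step 1: a random path.} Choose $b_0\in Q_0$ according to an extremal measure for $\Cp(Q_0)$, normalized to have mass one. Given $b_{j-1}$, choose $b_j$ uniformly from $k_jP_j$ packets supplied by Lemma \ref{step}(1), with exactly $k_j$ in each of $P_j$ intervals. Let $\PP$ be the law of this Markov chain, and write $I_j=I_{b_j}$.

By pigeonholing, there is a set $\Omega$ of paths with $\PP(\Omega)\ge(\log R)^{-C}$ on which
\[
\PP(I_j\mid b_i)\sim e^{-\varphi(i,j)}\qquad(i\le j),
\]
for constants $\varphi(i,j)$ with $\varphi(i,i)=0$ and $\varphi(j-1,j)=\log P_j$. For $i\le i'\le j\le j'$ we have, up to errors $O(\delta\log R)$,
\begin{equation}\label{incr}
0\le\varphi(i',j')-\varphi(i',j)\le\varphi(i,j')-\varphi(i,j)\le\log(r_j/r_{j'}).
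\end{equation}
Indeed, by the Markov property, the event
\[
\PP(I_{j'}\mid I_j,b_{i'})<R^{-\delta}\,\PP(I_{j'}\mid I_j,b_i)
\]
has probability at most $R^{-\delta}$. So does the event $\PP(I_{j'}\mid I_j,b_i)<R^{-\delta}r_{j'}/r_j$. Their union cannot contain $\Omega$. In particular,
\begin{equation}\label{times}
e^{\varphi(i,i')}\ga\prod_{i<j\le i'}P_j .
\end{equation}

\emph{Step 2: regular ranges of scales.} Give the range of levels $[i,j]$ the length $\log(r_i/r_j)$. For $l\le N^3+1$, let $\cP_l$ be the partition of $[0,m]$ into $N^l$ equal ranges, with endpoints rounded to levels. The rounding errors are negligible because $\eta$ is small.

On $[j,j']\in\cP_{l+1}$ contained in $[i,i']\in\cP_l$, define
\[
\gamma_l=\frac{\varphi(i,j')-\varphi(i,j)}{\log(r_j/r_{j'})},\qquad\bar\gamma_l=\frac{\varphi(i,i')}{\log(r_i/r_{i'})}.
\]
Then $\bar\gamma_l$ is the average of $\gamma_l$ over $[i,i']$. By \eqref{incr}, $0\le\bar\gamma_{l+1}\le\gamma_l\le1$ up to $O(\delta)$. With $\mathbb E$ denoting the average over all scales,
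\[
\mathbb E(1-\bar\gamma_{l+1})^2\ge\mathbb E(1-\bar\gamma_l)^2+\mathbb E(\gamma_l-\bar\gamma_l)^2-O(\delta).
\]
So $\mathbb E(\gamma_l-\bar\gamma_l)^2\le2N^{-3}$ for some $l\le N^3$. Fix this $l$.

Call $[i,i']\in\cP_l$ \emph{regular} if the average of $|\gamma_l-\bar\gamma_l|$ over it is at most $1/N$. The other ranges have total length at most $\e\log M_*$. On a regular range put $M=r_i/r_{i'}$ and $\gamma=\min(\bar\gamma_l,1)$. At every endpoint $j$ of $\cP_{l+1}$ in this range,
\begin{equation}\label{reg}
|\varphi(i,j)-\gamma\log(r_i/r_j)|\le2N^{-1}\log M .
\end{equation}

\emph{Step 3: crossing one range.} Let $[i,i']\in\cP_l$ and $M=r_i/r_{i'}$. Suppose that a measure $\nu\le\PP$ on $\Omega$ has mass $\ga1$, and that $\nu(b_i\in\cT)\le\Delta W(\cT)$ for all tests. We claim that some $\nu_1\le\nu$ of mass $\ga1$ satisfies $\nu_1(b_{i'}\in\cT)\la\Delta_1W(\cT)$, where:
\begin{enumerate}
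\item[(a)] we can always take $\Delta_1=\Delta$;
\item[(b)] if the range is regular and $\gamma\ge\e$, we can take $\Delta_1=M^{O(\e)}\Delta\prod_{i<j\le i'}(k_jP_j^2)^{-1}$.
\end{enumerate}
For (a), take $\nu_1=\nu$. If $b_{i'}$ lies in a test with ellipse $F$, then by \eqref{nest} the packet $b_i$ lies in one fixed test with ellipse $R^{C\delta}F$.

For (b), discard the $b_i$ with $\nu(b_i)\le\frac12\nu(\Omega)\PP(b_i)$. Independently of the rest of the path, choose $V$ uniformly in $v_{b_i}+C_{b_i}$ and $X$ uniformly in $x_{b_i}/r_i+C_{b_i}$, using a very fine finite grid. Put $\ell=(b_i,V,X)$. Let $r_iT$ be the time from the start of $I_i$ to the start of $I_{i'}$.

We verify the hypotheses of Theorem \ref{geo}, separately for each $I_i$. Given $b_i$, the $\nu$-law of $I_j$ charges $O(e^{\varphi(i,j)})$ intervals, each with probability $\la e^{-\varphi(i,j)}$. With \eqref{reg} and the choice of $N$, this gives hypothesis (1).

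For hypothesis (2), we use that $|F+F_1|\,|F\cap F_1|\sim|F|\,|F_1|$ for any two ellipses. Given $F$, group the packets $b$ by Lemma \ref{classes}, according to an ellipse $F'\supset F$ comparable to $F+C_b$. Put $\theta=|F'|/|F|$. Each packet in the group gives probability $\la\theta^{-2}$ to the event $V\in v+F$, $X\in x+F$. The packets that contribute have total measure $\la\Delta W(F')\le\theta^{1+\e}\Delta W(F)$. So the event has measure $\la\Delta W(F)$.

Divide $V$ and $X$ by $R^4$, and apply Theorem \ref{geo} with $\omega=\delta$ and $D$ large. We get a measure $\nu'$ on pairs $(\ell,I_{i'})$ of mass $\ga1$. \emph{Keep} a pair if
\[
\nu'(\ell,I_{i'})\ge R^{-C\delta}\,\PP(\ell)\,e^{-\varphi(i,i')}.
\]
For large $C$, the kept pairs carry half of $\nu'$. For each interval $I$, with its corresponding value $t$ of $T$, and each ellipse $F'$ that occurs below,
\begin{equation}\label{count}
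\PP\big(\ell:(\ell,I)\text{ is kept},\ V\in v+F',\ X+tV\in x+M^{-1}F'\big)\la M^{-1-\gamma+O(\e)}\Delta W(F').
\end{equation}
Define $\nu_1$ by multiplying the $\nu$-weight of each path by the probability, over $V$ and $X$, that $(\ell,I_{i'})$ is kept. Its mass is $\ga1$.

Fix a test $\cT=(I,F,v,x)$ at level $i'$. Group the packets $b_i$ that can reach $\cT$ by Lemma \ref{classes}, according to an ellipse $F'$ comparable to $F+MC_{b_i}$. By \eqref{nest}, the lines $\ell$ attached to one group satisfy the conditions in \eqref{count}, for fixed centres and with $F'$ enlarged. The number of packets of $\cT$ that can be reached from one $b_i$ is
\[
\la\frac{|F\cap MC_{b_i}|}{|C_{b_{i'}}|}\la\frac{M|F|}{|F'|},
\]
since $|C_{b_{i'}}|\sim M|C_{b_i}|$. Each of them is reached along $\la1$ paths, and each path has probability $\prod(k_jP_j)^{-1}$. Moreover $F\subset F'\subset R^{C\delta}MF$, so $W(F')/|F'|\la M^\e W(F)/|F|$. Combining these facts with \eqref{count},
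\[
\nu_1(b_{i'}\in\cT)\la M^{-\gamma+O(\e)}\Delta W(F)\prod_{i<j\le i'}(k_jP_j)^{-1}.
\]
Now (b) follows from \eqref{times}.

\emph{Step 4: conclusion.} Start with $\nu=\PP|_\Omega$ and $\Delta=1/\Cp(Q_0)$, and cross the ranges of $\cP_l$ in order. Where (b) applies, it gains $\prod c_j^3$ up to $M^{O(\e)}$. On a regular range with $\gamma<\e$ we use (a); there $\prod c_j\la M^\e$ by \eqref{times}. On an irregular range we also use (a); there $\prod c_j\le M$, and the product of these $M$ is at most $M_*^\e$. The resulting law of $b_m$ is a measure on $Q$ that proves \eqref{capgain}.
\end{proof}

\subsection{The thinnest boxes}\label{curved}
When $\mu(a)$ is close to $1$, Lemma \ref{classes} is not available for large $M$. Here we use the rotation of the boxes to our advantage.

\begin{proposition}\label{edge}
Suppose that $r(a)\le R^{1-2\e}$ and $\mu(a)>1/\Lambda$. Then there is a shape $a'$ such that $M=r(a')/r(a)\in[\Lambda^{1/3},R^\e]$ and $G(a)\la M^{O(\e)}G(a')$.
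\end{proposition}

\begin{proof}
By symmetry assume $a_1^2\le a_2<\Lambda a_1^2$, and write $r=r(a)$. Let $Q$ nearly attain $G(a)$. Choose weights $y_\cT$ covering $Q$ with $\sum y_\cT W(\cT)\le2\Cp(Q)$. Call a test \emph{thick} if its minor semiaxis is at least $\Lambda a_2$, and \emph{thin} otherwise. Let $Q_1$ consist of the packets for which the thick tests have total weight at least $1/2$. Let $Q_2=Q\setminus Q_1$.

\emph{Thick tests.} The pair $a^\flat=(a_1/\Lambda,\Lambda a_2)$ is a shape, with $r(a^\flat)=r$ and $\mu(a^\flat)\le1/\Lambda$. For a box $\hat S$ of shape $(a_1,\Lambda a_2)$, tile each time interval of length $r$ by tubes of velocity $v_{\hat S}$ and cross-section comparable to $rC_{\hat S}$.

Up to constants, $C_{\hat S}$ contains $C_S$ for each box $S$ of shape $a$ or $a^\flat$ near $\hat S$. Apply local orthogonality twice. The total mass of the packets of shape $a$ with boxes in $\hat S$ that meet such a tube is $\la$ the total mass of the packets of shape $a^\flat$ with boxes near $\hat S$ that lie in the enlarged tube.

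Let $Q^\flat$ collect the latter packets, over all tubes that meet a packet of $Q_1$ with box in $\hat S$. Then $m(Q_1)\la m(Q^\flat)$. The ellipse of a thick test containing $b$ contains both $C_b$ and a disc of radius $\Lambda a_2$. It therefore contains a fixed multiple of $C_{\hat S}$. So the enlarged thick tests, with weights $2y_\cT$, cover $Q^\flat$. Consequently $\Cp(Q^\flat)\la\Cp(Q)$ and
\[
m(Q_1)^3\la G(a^\flat)\Cp(Q).
\]
Proposition \ref{block} applies to $a^\flat$ and finishes this case.

\emph{Thin tests.} We claim that a thin test contains packets from only $O(\Lambda^6)$ boxes. Let $F$ be its ellipse, let $\mathbf n$ be the unit normal to the major axis, and let $s,s'$ be the centres of two such boxes.

Since $C_S\subset F$, we have $|\mathbf n\cdot\partial_1v|\lesssim\Lambda a_2/a_1\le\Lambda^2a_1$ at $s$ and at $s'$. By \eqref{dv}, the direction of $\partial_1v$ is $s_1-s_2$ plus a constant. So $s_1-s_2$ varies by $O(\Lambda^2a_1)$ along the segment from $s$ to $s'$. Along this segment, $|\mathbf n\cdot\partial_1v|\lesssim\Lambda^2a_1$ and $|\mathbf n\cdot\partial_2v|\sim1$. Since $|\mathbf n\cdot(v(s)-v(s'))|\le2\Lambda a_2$, we get
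\[
|s_2-s_2'|\lesssim\Lambda a_2+\Lambda^2a_1|s_1-s_1'|,\qquad|s_1-s_1'|\lesssim|s_2-s_2'|+\Lambda^2a_1 .
\]
Hence $|s_1-s_1'|\lesssim\Lambda^2a_1$ and $|s_2-s_2'|\lesssim\Lambda^4a_2$, which proves the claim.

Each box contributes $O(|F|/(a_1a_2))$ packets to the test. The ratio of the semiaxes of $F$ is $\gtrsim a_1/(\Lambda a_2)$. So a thin test contains $O(\Lambda^7W(F)/W_a)$ packets, and therefore $\#Q_2\lesssim\Lambda^7\Cp(Q)/W_a$. By H\"older's inequality,
\begin{equation}\label{thin}
\frac{m(Q_2)^3}{\Cp(Q)}\lesssim\frac{\Lambda^7}{W_a}\Big(\sum_bm_b^{3/2}\Big)^2 .
\end{equation}

Now apply Lemma \ref{BN} with $H=H_1$, and keep the class $\cX$ that contributes most to this sum. For kind (i), each $p$ is a parent of $\la H_1^2$ packets, so \eqref{groups} gives
\[
\sum_\cX m_b^{3/2}\la H_1^{1/2}\sum_pm_p^{3/2}\la(H_1W_{a'}G(a'))^{1/2}\lesssim(H_1^\e W_aG(a'))^{1/2}.
\]
For kinds (ii) and (iii) there is $\sigma\ge H_1$ with
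\[
\sum_\cX m_b^{3/2}\la\sigma^{2\e}\sum_{S,B}m(u_S,B)^{3/2},
\]
where $B$ runs over the $\sigma$-cubes. Put $a'=a/\sqrt\sigma$. By (W2), $m(u_S,B)$ is controlled by the mass of a set of packets of shape $a'$. This set lies in a test with ellipse $R^{C\delta}C_S$. By \eqref{groups},
\[
\sum_\cX m_b^{3/2}\la\sigma^{2\e}(W_aG(a'))^{1/2}.
\]
In every case $M\ge H_1$, so $\Lambda^7\lesssim M^{7\e}$. Substituting into \eqref{thin} completes the proof.
\end{proof}

\subsection{End of the proof of Proposition \ref{local}}
Start from the shape $a^0$ with both sides comparable to $R^{-\e}$. The triangle inequality, Bernstein's inequality and \eqref{groups} give
\[
\int_0^R\!\!\int|u|^3\la R^{O(\e)}\sum_bm_b^{3/2}\la R^{O(\e)}G(a^0)^{1/2}.
\]
Apply Propositions \ref{block} and \ref{edge} a bounded number of times. We reach a shape $a$ with $r(a)>R^{1-2\e}$ and $G(a^0)\la R^{O(\e)}G(a)$. There are at most $R^{2\e}$ time intervals at this scale, so $m(Q)\lesssim R^{2\e}$ for every $Q$.

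Consider a test $\cT=(I,F,v,x)$ at this scale. The boxes of its packets have total area $O(|F|)$, so
\[
m(\cT)\lesssim\|\psi\widehat f\|_\infty^2|F| .
\]
Up to negligible errors, the masses of its packets depend only on the restriction of $f$ to one translate of $R^{1+\delta}F$. Plancherel's theorem therefore also gives
\[
m(\cT)\la R^2\|f\|_\infty^2|F| .
\]
Thus $m(\cT)\la A^2W(\cT)$. By the definition of capacity, $m(Q)\la A^2\Cp(Q)$. Since $A\ge1$, we conclude that $G(a)\la R^{4\e}A^2$, and hence
\[
\int_0^R\!\!\int|u|^3\la R^{O(\e)}A .
\]
Taking $\delta$ small and renaming $\e$ proves Proposition \ref{local} for $\alpha<1$.

\section{A proof for $\alpha>1$}

Here we use the coordinates $s=\xi$ and allow only square shapes. The normalized phases $h_S$ have bounded derivatives and uniformly definite Hessians. The ellipses $C_S$ are comparable to discs, so \eqref{nest} and Lemma \ref{classes} are immediate.

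In the proof of Lemma \ref{BN} we now have $|q|\sim1$. Hence $Z$ is empty and kind (i) does not occur. The rest of that proof is unchanged, as are Lemma \ref{step} and Proposition \ref{block}. Every square shape has $\mu(a)\le R^{-\e}\le1/\Lambda$, so Proposition \ref{edge} is not needed. Section 3.5 then proves Proposition \ref{local} for $\alpha>1$. This completes the proof of Theorem \ref{main}.

\section{Appendix: higher dimensions via the wave equation}

We prove Theorem \ref{high} by the classical device of subordination to the wave group. Let $d=n-1$ and $\frac{2d}{d-1}\le p<\infty$. The local smoothing theorem of \cite{O2} (see also \cite{Wa}) states that
\[
\|e^{it\sqrt{-\Delta}}f\|_{L^p(\R^d\times[1,2])}\lesssim\|f\|_{W^{\beta,p}}\qquad\text{for }\beta>(d-1)\big(\tfrac12-\tfrac1p\big)-\tfrac1p .
\]
Let $\psi\in C_c^\infty(\R^d\setminus\{0\})$ and put
\[
w(x,s)=\int\psi(\xi)\widehat f(\xi)e(x\cdot\xi+s|\xi|)\,d\xi .
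\]
Rescaling and summing over dyadic ranges of $s$ gives
\[
\|w\|_{L^p(\R^d\times[-CR,CR])}\lesssim R^{(d-1)(\frac12-\frac1p)+\e}\|f\|_p .
\]
Choose $\chi\in C_c^\infty(0,\infty)$ with $\chi(|\xi|)=1$ on the support of $\psi$. Then
\[
U(t)\psi(D)f(x)=\int k_t(s)w(x,s)\,ds,\qquad k_t(s)=\int\chi(\rho)e(t\rho^\alpha-s\rho)\,d\rho .
\]
The operator with kernel $k_t(s)$ is bounded on $L^2(\R)$, by the change of variables $\rho\mapsto\rho^\alpha$. For $0\le t\le R$, the function $k_t$ has $L^2$ norm $O(1)$ and decays rapidly for $|s|\ge CR$. Hence $\|k_t\|_1\lesssim R^{1/2}$. By interpolation, the operator maps $L^p(\R)$ to $L^p([0,R])$ with norm $O(R^{1/2-1/p})$.

The contribution of $|s|\ge CR$ is negligible, because $\|w(\cdot,s)\|_p$ grows at most polynomially in $s$. Therefore
\[
\|U(t)\psi(D)f\|_{L^p(\R^d\times[0,R])}\lesssim R^{d(\frac12-\frac1p)+\e}\|f\|_p .
\]
Rescale with $R=2^{k\alpha}$ and sum over the Littlewood--Paley pieces. This proves Theorem \ref{high}.

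\end{document}
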